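\documentclass[letterpaper,oneside]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\sos}{\trianglelefteq}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{On the noise tolerance of semidefinite relaxations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Semidefinite programming (SDP) relaxations of maximum likelihood problems are often tight when the noise is small. We ask how much Gaussian noise can be tolerated by the best relaxation of a given size. For an arbitrary model, we prove that no relaxation of size $m$ stays tight beyond the threshold predicted by polynomials of degree $O(\log m)$, up to logarithmic factors in the dimension. The result is unconditional, and it covers every choice of auxiliary variables and of constraints that do not depend on the data. For tensor principal component analysis of order $k\ge3$ in dimension $n$ we also prove a matching tightness theorem. Hence the optimal noise tolerance of polynomial-size SDPs for this problem is $n^{-k/4}$, up to logarithmic factors. The main tool is an approximation theorem: after smoothing, every positive semidefinite $m\times m$ matrix function on the hypercube is exponentially close to a Hermitian square of low degree.
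\end{abstract}

\maketitle

\section{Introduction}

Suppose that an unknown point $\bar y$ of a model $\Y\subseteq\RR^N$ is observed as $\theta=\bar y+\sigma g$, where $g$ is a standard Gaussian vector. The maximum likelihood estimate (MLE) solves
\begin{equation}\tag{$E_\theta$}
\min_{y\in\Y}\ \|y-\theta\|^2 .
\end{equation}
Cifuentes, Agarwal, Parrilo and Thomas \cite{CAPT} showed that, for a large class of algebraic models, an SDP relaxation solves this nonconvex problem exactly when $\sigma$ is small enough. They also showed that this property depends on the formulation, and they asked how to choose the best one \cite[\S7]{CAPT}. In high dimension the question becomes quantitative: how much noise can any formulation of reasonable size tolerate?

\begin{example}[Nearest rank-one tensor]\label{ex:intro}
Let $\Y$ be the variety of $n\times n\times n$ tensors of rank at most one, and let $\|\bar y\|=1$. The explicit tightness guarantee of \cite[\S3]{CAPT} requires $\sigma\lesssim n^{-3/2}$. The MLE itself is accurate as long as $\sigma\ll n^{-1/2}$ \cite{RM}. We will see that the threshold for SDPs lies strictly in between. One relaxation of size $O(n^3)$ is tight with high probability for $\sigma\lesssim n^{-3/4}/\sqrt{\log n}$. At $\sigma=n^{-3/4+\epsilon}$, with $0<\epsilon\le1/4$, \emph{every} relaxation that is tight with constant probability has size $\exp(\Omega(n^{4\epsilon}/\log^2n))$.
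\end{example}

We use the following broad notion of relaxation. Here $\bullet$ is the trace inner product.

\begin{definition}\label{def:relax}
An \emph{SDP relaxation of size $m$} of $(E_\theta)$ is a family of problems
\begin{equation}\tag{$P_\theta$}
\inf_{S\in\mathcal S}\ F_\theta\bullet S .
\end{equation}
The set $\mathcal S$ is an affine section of the cone of positive semidefinite (PSD) $m\times m$ matrices, and it does not depend on $\theta$. The map $\theta\mapsto F_\theta$ is Borel measurable. For every $y\in\Y$ there is $S(y)\in\mathcal S$ with $F_\theta\bullet S(y)=\|y-\theta\|^2$ for all $\theta$. The relaxation is \emph{tight} at $\theta$ if $\val(P_\theta)=\val(E_\theta)$.
\end{definition}

This includes the Shor relaxation of any quadratic description of $\Y$, with any auxiliary variables and redundant constraints. It also includes every level of the sum-of-squares (SOS) hierarchy. The maps $y\mapsto S(y)$ and $\theta\mapsto F_\theta$ need not be algebraic, or even computable.

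\subsection*{Contributions and structure of the paper}

Section~\ref{s:fact} recalls how relaxations give rise to PSD factorizations. Section~\ref{s:binary} treats binary noise and contains our main tool, Theorem~\ref{thm:approx}. It approximates a smoothed PSD matrix function by a Hermitian square of degree $2d$, with an error that decays as $2^{-d}$.

The main result is Theorem~\ref{thm:main} in Section~\ref{s:main}. It bounds the value of every relaxation of size $m$, for every model $\Y$. The only input is a bound on the first $O(\log mN)$ moments of the inner product of two random points of $\Y$. Thus the ``low-degree'' calculation, which is widely used to predict hardness, proves lower bounds against all SDP relaxations of Gaussian estimation problems.

Section~\ref{s:app} gives two applications. Theorem~\ref{thm:tensor} determines, up to logarithmic factors, the optimal noise tolerance of polynomial-size SDPs for tensor principal component analysis (PCA) of every order. Theorem~\ref{thm:sparse} shows that sparse PCA also has a gap between the statistical and the semidefinite thresholds. A matrix inequality used in Section~\ref{s:binary} is proved in Appendix~\ref{s:appendix}.

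\subsection*{Related work}

Tightness under random noise has mostly been studied for one relaxation at a time; see for instance \cite{BBS,ZB,CL}. Relaxations for rank-one tensor approximation were proposed in \cite{NW}. For tensor PCA, SOS gives approximate recovery up to $\sigma\approx n^{-k/4}$ \cite{HSS}, and higher levels trade size for noise \cite{BGL,RRS}. Nearly matching lower bounds for the SOS hierarchy are proved in \cite{HKPRSS,PR} by pseudo-calibration \cite{BHKKMP}. Those proofs analyze particular moment matrices, and they do not address other relaxations. It has been conjectured that the failure of low-degree polynomials implies SOS lower bounds in general \cite{HKPRSS,RSS}. Proposition~\ref{prop:refute} proves an implication of this type for additive Gaussian noise, with a logarithmic loss, and for all SDPs.

Lower bounds against all SDPs rest on PSD factorizations \cite{GPT,FMPTW}. Some convex semialgebraic sets have no exact lift at all \cite{Sch}. Lee, Raghavendra and Steurer \cite{LRS} proved superpolynomial size bounds for worst-case combinatorial problems. Their hard instances depend on a small subset of the variables, which typical random instances do not. For random instances, lower bounds are known against linear programs \cite{BFP,BCR}. We do not know of earlier ones against general SDPs.

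Our proof borrows two ideas. From \cite{LRS} we take the plan of approximating one side of a factorization by a low-degree square. Their approximation is built by entropy maximization against a test function, and its degree is polynomial in the inverse accuracy. Ours holds in norm, and its degree is logarithmic in the inverse accuracy. From \cite{BHKKMP} we take the truncated likelihood ratio as a test function. The approximation theorem is proved by tensorizing a two-point inequality for Schatten norms, as in matrix hypercontractivity \cite{BCL,BRW}. We recall, but have not verified, that a tensorized smoothing estimate also appears in a 2026 OpenAI preprint on the matching polytope, and we claim no priority for that general strategy.

\section{Relaxations and Factorizations}\label{s:fact}

A function $f(u,v)$ on a product set has a \emph{PSD factorization of size $m$} if $f(u,v)=A(u)\bullet B(v)$ for some PSD matrices $A(u),B(v)$ of size $m\times m$. All matrices are real. We write $\|\cdot\|_F$ for the Frobenius norm and $\|\cdot\|_p$ for the Schatten $p$-norm. The three lemmas of this section are standard; compare \cite{GPT,BDP,KWB}.

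\begin{lemma}\label{lem:dual}
If $\val(P_\theta)>-\infty$, then there is $B_\theta\succeq0$ such that
$\|y-\theta\|^2-\val(P_\theta)=S(y)\bullet B_\theta$ for all $y\in\Y$.
\end{lemma}

\begin{proof}
The range of a matrix of maximal rank in $\mathcal S$ contains the ranges of all the others. After restricting to this subspace, $(P_\theta)$ is strictly feasible. So the dual optimum is attained and equals $\val(P_\theta)$. Let $B_\theta$ be an optimal dual slack matrix, extended by zero.
\end{proof}

\begin{lemma}\label{lem:normalize}
Suppose that $u$ ranges over a finite set, that $0\le f\le H$, and that $f$ has a PSD factorization of size $m$. Then it has one of size at most $m$ with $\tr A(u)\le m$ and $\tr B(v)\le H$.
\end{lemma}

\begin{proof}
Compress all matrices to the span of the ranges of the $A(u)$. Let $\bar A\succ0$ maximize the determinant over the convex hull of the $A(u)$. After a congruence, $\bar A=I$. First-order optimality gives $\tr(A(u)-I)\le0$. Moreover, $\tr B(v)=\bar A\bullet B(v)$ is an average of values of $f$.
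\end{proof}

For $s\in\RR^K$ and $U\subseteq[K]$ we write $s^U=\prod_{i\in U}s_i$. Throughout, $u$ and $u'$ are independent samples from a finitely supported distribution $\pi$.

\begin{lemma}\label{lem:moment}
Let $s(u)\in\RR^K$, and let $h(u)$ take values in a Euclidean space. Then
\[
\sum_{|U|=j}\bigl\|\EE_u\, s(u)^U h(u)\bigr\|^2\ \le\ \frac1{j!}\,\EE\,\ip{h(u)}{h(u')}\,\ip{s(u)}{s(u')}^j .
\]
\end{lemma}

\begin{proof}
The right side equals $\frac1{j!}\sum_{i_1,\dots,i_j}\|\EE_u\, s_{i_1}\cdots s_{i_j}h\|^2$. Keep only the terms with distinct indices.
\end{proof}

\section{The Case of Binary Noise}\label{s:binary}

In this section the noise $\varepsilon$ is uniform on $\{\pm1\}^K$. We identify a matrix function on the cube with its multilinear expansion $B(\varepsilon)=\sum_U\hat B(U)\varepsilon^U$. We write $\|B\|_{L^r}=(\EE\|B(\varepsilon)\|_F^r)^{1/r}$. The noise operator is $T_\rho B=\sum_U\rho^{|U|}\hat B(U)\varepsilon^U$.

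The product measure with mean $s\in[-1,1]^K$ has density $\sum_Us^U\varepsilon^U$. A truncation of this sum takes negative values. The next theorem says that small PSD factorizations can hardly detect them.

\begin{theorem}\label{thm:binary}
Let $K\ge4$ and $\rho=1/(70\sqrt{\log_2K})$. Given vectors $\tau(u)\in[-1,1]^K$ and an integer $d\ge0$, put
\[
L_u(\varepsilon)=\sum_{|U|\le2d}(\rho\,\tau(u))^U\varepsilon^U .
\]
If $f(u,\varepsilon)\in[0,H]$ has a PSD factorization of size $m$, then
\[
\EE_u\EE_\varepsilon\, f(u,\varepsilon)L_u(\varepsilon)\ \ge\ -2^{1-d}m^{3/2}H\,
\Bigl(\sum_{j=0}^{2d}\frac{\EE\,|\ip{\tau(u)}{\tau(u')}|^j}{j!}\Bigr)^{1/2}.
\]
\end{theorem}

We derive this from the following approximation theorem.

\begin{theorem}\label{thm:approx}
Let $K$ and $\rho$ be as above. Let $B(\varepsilon)$ be PSD $m\times m$ matrices with $\tr B(\varepsilon)\le H$. For every $d\ge0$ there is a rectangular matrix polynomial $b_d$ of degree at most $d$ such that
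\[
\|T_\rho B-b_db_d^\top\|_{L^2}\ \le\ 2^{1-d}\sqrt m\,H .
\]
\end{theorem}

Without the requirement that the approximant be PSD, one could simply truncate $T_\rho B$. To keep positivity we construct a square root of $T_\rho B$ whose coefficients decay geometrically. We do so one coordinate at a time, using the following inequality. Its proof is in Appendix~\ref{s:appendix}.

\begin{lemma}[Two-point inequality]\label{lem:twopoint}
Let $1<p\le2$, $w\ge1$, and let $\rho>0$ satisfy $\rho^2\le(p-1)/(8w^p)$. For any PSD matrices $Z_+,Z_-$ of equal size there are symmetric matrices $\alpha,\beta$ with
\[
(\alpha\pm\beta)^2=\frac{1\pm\rho}2\,Z_++\frac{1\mp\rho}2\,Z_-,
\qquad
\tr(\alpha^2+w\beta^2)^p\le\frac{\tr Z_+^p+\tr Z_-^p}2 .
\]
\end{lemma}

The constants do not depend on the size of the matrices. This lets us apply the lemma to Gram matrices, whose size doubles with each coordinate. Consider the block row
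\[
e(\varepsilon)=\bigl(w^{-|U|/2}\varepsilon^U I_m\bigr)_{U\subseteq[K]}\ \in\RR^{m\times m2^K}.
\]

\begin{lemma}\label{lem:tensorize}
Let $p,w,\rho$ be as in Lemma~\ref{lem:twopoint}. For every $K\ge0$ and every PSD-valued function $B$ on $\{\pm1\}^K$ there is a matrix $Z\succeq0$ such that
\[
T_\rho B(\varepsilon)=e(\varepsilon)\,Z\,e(\varepsilon)^\top\quad\text{for all }\varepsilon,
\qquad
\tr Z^p\le\EE\tr B(\varepsilon)^p .
\]
\end{lemma}

\begin{proof}
For $K=0$ take $Z=B$. For $K\ge1$ write $\varepsilon=(\varepsilon',\varepsilon_K)$, so that
$e(\varepsilon)=\bigl(e(\varepsilon'),\ w^{-1/2}\varepsilon_Ke(\varepsilon')\bigr)$.
By induction there are matrices $Z_\pm$ for the functions $B(\cdot,\pm1)$. Apply Lemma~\ref{lem:twopoint} to them, and set
\[
Z=\begin{pmatrix}\alpha\\ \sqrt w\,\beta\end{pmatrix}\begin{pmatrix}\alpha\\ \sqrt w\,\beta\end{pmatrix}^{\!\top}.
\]
Then
\[
e(\varepsilon)Ze(\varepsilon)^\top=e(\varepsilon')(\alpha+\varepsilon_K\beta)^2e(\varepsilon')^\top
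=\sum_\pm\frac{1\pm\rho\varepsilon_K}2\,e(\varepsilon')Z_\pm e(\varepsilon')^\top=T_\rho B(\varepsilon).
\]
The nonzero eigenvalues of $Z$ are those of $\alpha^2+w\beta^2$. Hence $\tr Z^p\le\frac12(\tr Z_+^p+\tr Z_-^p)\le\EE\tr B^p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Let $q=\log_2K\ge2$, $p=q/(q-1)$ and $w=24$. Then $(p-1)/(8w^p)\ge1/(4608\,q)\ge\rho^2$. Take $Z$ from Lemma~\ref{lem:tensorize}, and note that $\|Z\|_p\le H$. The function $b(\varepsilon)=e(\varepsilon)Z^{1/2}$ satisfies $bb^\top=T_\rho B$. Its coefficients satisfy $\|\hat b(U)\|_F^2=24^{-|U|}\tr Z_{UU}$.

Let $J$ be block diagonal with blocks $2^{-|U|}I_m$. By the choice of $q$,
\[
\|J\|_q^q=m(1+2^{-q})^K=m(1+1/K)^K\le 3m .
\]
H\"older's inequality now gives
\begin{equation}\label{eq:decay}
\sum_U12^{|U|}\|\hat b(U)\|_F^2=Z\bullet J\le\|Z\|_p\|J\|_q\le2\sqrt m\,H=:H' .
\end{equation}
Bonami's inequality \cite[Ch.~9]{OD} states that $\|h\|_{L^4}^2\le\sum_U3^{|U|}\hat h(U)^2$ for scalar functions $h$. It extends to matrix functions with the Frobenius norm, by applying the triangle inequality in $L^2$ to the sum of the squared entries. Let $b_d$ be the part of $b$ of degree at most $d$. By \eqref{eq:decay},
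\[
\|b\|_{L^4},\ \|b_d\|_{L^4}\le\sqrt{H'},\qquad\|b-b_d\|_{L^4}\le2^{-d-1}\sqrt{H'} .
\]
Finally, $bb^\top-b_db_d^\top=(b-b_d)b^\top+b_d(b-b_d)^\top$. By Cauchy--Schwarz, this has $L^2$ norm at most $2^{-d}H'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:binary}]
Write $f=A(u)\bullet B(\varepsilon)$ as in Lemma~\ref{lem:normalize}. Let $P$ be the part of $T_\rho B$ of degree at most $2d$. Then
\[
\EE_\varepsilon\,f(u,\varepsilon)L_u(\varepsilon)=A(u)\bullet P(\tau(u)).
\]
Let $Q$ be the multilinear polynomial that agrees with $b_db_d^\top$ on $\{\pm1\}^K$. Its values on $[-1,1]^K$ are averages of its values at the vertices, so $A(u)\bullet Q(\tau(u))\ge0$.

It remains to bound the contribution of $W=P-Q$. Since $\deg Q\le2d$, the function $W$ is an orthogonal projection of $T_\rho B-Q$. So $\|W\|_{L^2}\le2^{1-d}\sqrt m\,H$. By Cauchy--Schwarz,
\[
\bigl|\EE_u\,A(u)\bullet W(\tau(u))\bigr|
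=\Bigl|\sum_{|U|\le2d}\hat W(U)\bullet\EE_u\,\tau(u)^UA(u)\Bigr|
\le\|W\|_{L^2}\Bigl(\sum_{|U|\le2d}\|\EE_u\,\tau(u)^UA(u)\|_F^2\Bigr)^{1/2}.
\]
Now apply Lemma~\ref{lem:moment}, using $0\le A(u)\bullet A(u')\le m^2$.
\end{proof}

\section{The Case of Gaussian Noise}\label{s:main}

We return to the observation $\theta=\bar y+\sigma g$. The model enters our bound only through the following quantity.

\begin{definition}
For a finitely supported distribution $\pi$ on unit vectors of $\RR^N$, let
\[
\Phi_\pi(\lambda,D)=\sum_{1\le j\le D}\frac{\lambda^{2j}}{j!}\,\EE\,|\ip u{u'}|^j .
\]
\end{definition}

\begin{theorem}[Main result]\label{thm:main}
There is an absolute constant $C$ with the following property. Let $\bar y\in\Y\subseteq\RR^N$, and let $R>0$ satisfy $\|\bar y\|\le R$. Let $\pi$ be a finitely supported distribution on unit vectors $u$ with $Ru\in\Y$. Given $m\ge1$ and $c\ge1$, put
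\begin{equation}\label{eq:param}
\lambda=Cc\sqrt{\log(2Nc)},\qquad D=C\log(2mNc).
\end{equation}
Then for every $\sigma>0$ and every SDP relaxation of size $m$,
\[
\Prob\bigl[\val(P_\theta)\ge\|\theta\|^2+3R^2-2\sigma Rc\bigr]\ \le\ 18\,\Phi_\pi(\lambda,D)+\frac1N .
\]
\end{theorem}

When $\Phi_\pi$ is small, the relaxation thus behaves as if $\Y$ contained a direction with correlation $c$ with the noise. A duality gap follows as soon as this spurious solution beats the true one.

\begin{corollary}\label{cor:sphere}
Let $\Y$ be a subset of the unit sphere of $\RR^N$, $N\ge2$, and let $\pi$ be finitely supported on $\Y$. Define $\lambda,D$ by \eqref{eq:param} with
\[
c=\frac2\sigma+\EE\sup_{y\in\Y}\ip gy+\sqrt{2\log N}.
\]
Then every SDP relaxation of size $m$ is tight with probability at most $18\,\Phi_\pi(\lambda,D)+2/N$.
\end{corollary}

\begin{proof}
By Gaussian concentration, $\sup_{y}\ip gy\le c-2/\sigma$ with probability at least $1-1/N$. In that event
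$\val(E_\theta)\ge\|\theta\|^2-1-2\sigma\sup_y\ip gy\ge\|\theta\|^2+3-2\sigma c$. Apply Theorem~\ref{thm:main} with $R=1$.
\end{proof}

\subsection{Discussion of the assumptions}

Without the absolute values, $1+\Phi_\pi(\lambda,D)$ is the squared norm of the degree-$D$ likelihood ratio for testing $\lambda u+g$ against $g$ \cite{KWB}. The absolute values make little difference. If $t_j$ is the $j$-th term of $\Phi_\pi$ and $t_0=1$, then $t_j^2\le2t_{j-1}t_{j+1}$ by Cauchy--Schwarz, so the even terms control the odd ones. Also $\Phi_\pi(\delta\lambda,D)\le\delta^2\Phi_\pi(\lambda,D)$ for $0<\delta\le1$. Hence a bounded low-degree likelihood ratio makes $\Phi_\pi$ small, after $\lambda$ is decreased by a constant factor.

Some restriction on the dependence of $\mathcal S$ on $\theta$ is unavoidable, since otherwise the optimal value could be written into the constraints. The relaxation may, however, depend on $\sigma$, and even on $\bar y$.

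\subsection{Proof of the main theorem}

The core of the proof is a statement about certifying upper bounds on $\ip gu$.

\begin{proposition}\label{prop:refute}
Let $\pi$ be a finitely supported distribution on unit vectors, let $c\ge1$, and let $G\subseteq\RR^N$ be a Borel set. Suppose that $c-\ip gu$ has a PSD factorization of size $m$ on $\operatorname{supp}\pi\times G$. Then
$\Prob[g\in G]\le18\,\Phi_\pi(\lambda,D)+1/N$, with $\lambda,D$ as in \eqref{eq:param}.
\end{proposition}

\begin{proof}
Write $\Phi=\Phi_\pi(\lambda,D)$ and $\gamma=\Prob[g\in G]$. We may assume that $\Phi\le1$.

\emph{Step 1: reduction to signs.} Let $M=\lceil C_0Nc^3\rceil$, $K=NM$, $\rho=1/(70\sqrt{\log_2K})$ and $t=4c$. For a large absolute constant $C_0$,
\[
\sqrt M\ge t/\rho\ge23c,\qquad M\ge36N .
\]
Let $d$ be the least positive integer with $2^{2-d}m^{3/2}(1+\sqrt K)\le1/(2N)$. If $C$ is large enough, then $t/\rho\le\lambda$ and $2d+1\le D$.

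Let $\iota:\RR^N\to\RR^K$ be the isometry that repeats each coordinate $M$ times and divides by $\sqrt M$. We realize $g$ as $\iota^\top\tilde g$, with $\tilde g$ standard Gaussian in $\RR^K$. Write $\tilde g_i=r_i\varepsilon_i$, where $r_i=|\tilde g_i|$ and the signs $\varepsilon_i$ are independent of $r$. Put $s=s(u)=t\,\iota u$. Then
\[
\ip gu=\frac1t\sum_ir_is_i\varepsilon_i,\qquad\|s\|=t,\qquad s_i^2\le\frac{t^2}M .
\]
The vector $\tau(u)=s(u)/\rho$ lies in $[-1,1]^K$. For fixed $r$, the function $\mathbf 1_G(g)(c-\ip gu)$ of $(u,\varepsilon)$ has a PSD factorization of size $m$, and it is at most $c+\|r\|$. Apply Theorem~\ref{thm:binary} and average over $r$. Since $1+\Phi\le2$, we obtain
\begin{equation}\label{eq:lower}
\EE[\mathbf 1_G\Psi]\ge-2^{2-d}m^{3/2}(c+\sqrt K)\ge-\frac c{2N},
\qquad\text{where}\quad
\Psi=\EE_u\Bigl[(c-\ip gu)\sum_{|U|\le2d}s^U\varepsilon^U\Bigr].
\end{equation}

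\emph{Step 2: $\Psi$ is close to a negative constant.} Let $a=a(u,r)=\frac1t\sum_ir_is_i^2$. Multiplying out, and using $\varepsilon_i^2=1$, gives $\Psi=c\Psi_1-\Psi_2/t-\Psi_3+\Psi_4/t$, where
\begin{align*}
\Psi_1&=\sum_{|U|\le2d}\EE_u[s^U]\,\varepsilon^U, &
\Psi_2&=\sum_{|U|\le2d+1}\ \sum_{i\in U}r_i\,\EE_u[s^U]\,\varepsilon^U,\\
\Psi_3&=\sum_{|U|\le2d-1}\EE_u[a\,s^U]\,\varepsilon^U, &
\Psi_4&=\sum_{|U|\le2d-1}\ \sum_{i\in U}r_i\,\EE_u[s_i^2s^U]\,\varepsilon^U .
\end{align*}
Let $e_j=t^{2j}\,\EE|\ip u{u'}|^j/j!$. Since $t\le\lambda/2$, we have $\sum_{j=1}^{2d+1}4^je_j\le\Phi$. We bound the four terms in $L^2(r,\varepsilon)$, by Parseval's identity and Lemma~\ref{lem:moment}. Note that $\EE\,r_ir_l\le1$ for all $i,l$. First,
\[
\|\Psi_1-1\|^2\le\sum_{j=1}^{2d}e_j\le\Phi,\qquad\|\Psi_2\|^2\le\sum_{j=1}^{2d+1}j^2e_j\le\Phi .
\]
The term $U=\emptyset$ of $\Psi_3$ is $\EE_ua$. As a function of $r$, it has mean $\kappa t$, where $\kappa=\EE r_i>3/4$, and variance at most $t^{-2}\sum_i(\EE_us_i^2)^2\le t^2/M$. For the other terms we use $0\le\EE_r\,a(u,r)a(u',r)\le t^2$. This gives
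\[
\|\Psi_3-\kappa t\|^2\le t^2(\Phi+1/M).
\]
For $\Psi_4$, let $h(u)=(s_i^3)_{i\in[K]}$, so that $\|h\|^2\le t^6/M^2$. Apply Cauchy--Schwarz to the sum over $i\in U$, and put $V=U\setminus\{i\}$. Then
\[
\|\Psi_4\|^2\le\sum_{j=1}^{2d-1}j\sum_{|V|=j-1}\|\EE_u\,s^Vh\|^2\le\frac{t^6}{M^2}\sum_{j=1}^{2d-1}j\,e_{j-1}\le\frac{2t^6}{M^2}.
\]
Since $t=4c$, $c\ge1$ and $\sqrt M\ge23c$, these bounds add up to
\[
\|\Psi-(c-\kappa t)\|\le6c\,(\sqrt\Phi+M^{-1/2}),\qquad\text{and}\qquad c-\kappa t\le-2c .
\]

\emph{Step 3: conclusion.} By Cauchy--Schwarz,
\[
\EE[\mathbf 1_G\Psi]\le-2c\gamma+6c\sqrt\gamma\,(\sqrt\Phi+M^{-1/2})\le-c\gamma+18c\,(\Phi+1/M).
\]
Comparing with \eqref{eq:lower} gives $\gamma\le18\Phi+18/M+1/(2N)\le18\Phi+1/N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G$ be the event in the statement. It is a Borel set, because the infimum in $(P_\theta)$ may be taken over a countable dense subset of $\mathcal S$. For $g\in G$ and $u\in\operatorname{supp}\pi$,
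\[
2\sigma R\,(c-\ip gu)=\bigl[\|Ru-\theta\|^2-\val(P_\theta)\bigr]+\bigl[\val(P_\theta)-\|\theta\|^2-3R^2+2\sigma Rc\bigr]+2R\bigl[R+\ip{\bar y}u\bigr].
\]
The first bracket has a PSD factorization of size $m$, by Lemma~\ref{lem:dual}. The second is a nonnegative function of $g$, and the third is a nonnegative function of $u$. So the sum has a factorization of size $m+2$. Apply Proposition~\ref{prop:refute} and enlarge $C$.
\end{proof}

\section{Applications}\label{s:app}

\subsection{Tensor PCA}

Fix $k\ge3$ and let $n\ge2$. Let $\Y\subseteq(\RR^n)^{\otimes k}$ be the variety of tensors of rank at most one, and let $\bar y=\bar x^1\otimes\dots\otimes\bar x^k$ with unit vectors $\bar x^i$. In this subsection all constants depend only on $k$.

\begin{theorem}\label{thm:tensor}
There is a constant $C$ such that the following hold.
\begin{enumerate}
\item[(i)] Every SDP relaxation of size $m$ is tight with probability at most
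\[
C\,(\sigma^{-2}+n)\,\frac{(\log mn)^{k/2-1}\log n}{n^{k/2}} .
\]
\item[(ii)] There is an explicit relaxation of size $O(n^k)$, independent of $\bar y$ and $\sigma$, that is tight and recovers the MLE with probability $1-o(1)$ whenever $\sigma\le n^{-k/4}/(C\sqrt{\log n})$.
\end{enumerate}
\end{theorem}

In particular, every polynomial-size relaxation has a duality gap with high probability once $\sigma\gg n^{-k/4}(\log n)^{k/4}$. The exponent of $\log m$ in (i) agrees with the known trade-off for SOS upper bounds on random tensors \cite{BGL,RRS}. We prove the matching tightness statement only for polynomial size.

Let $\X$ be the product of $k$ unit spheres of $\RR^n$. For $x\in\X$ and a tensor $T$, write $x^\otimes=x^1\otimes\dots\otimes x^k$ and $T(x)=\ip T{x^\otimes}$. Then $\val(E_\theta)=\|\theta\|^2-\mu^2$, where $\mu=\max_{\X}\theta(x)$. We will use the following standard consequence of a net argument.
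\begin{itemize}
\item[$(*)$] For a standard Gaussian tensor of format $n_1\times\dots\times n_l$, with $l\le k$, the multilinear form is $O(\sqrt{n_1+\dots+n_l})$ on all unit vectors, except with probability $e^{-(n_1+\dots+n_l)}$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:tensor}(i)]
We may assume that $\sigma^{-2}\le n^{k/2}$, since otherwise the bound is trivial. By $(*)$ there is $\omega=O(\sqrt n)$, $\omega\ge1$, such that $\max_\X g(x)\le\omega$ except with probability $e^{-n}$. In that event $\val(E_\theta)\ge\|\theta\|^2-R^2$, where $R=1+\sigma\omega$.

Apply Theorem~\ref{thm:main} with $c=2R/\sigma$, for which $3R^2-2\sigma Rc=-R^2$. The probability of tightness is at most $18\Phi_\pi(\lambda,D)+n^{-k}+e^{-n}$, where
\[
\lambda^2=O\bigl((\sigma^{-2}+n)\log n\bigr),\qquad D=O(\log mn).
\]
Let $u=x^\otimes$, with the $x^i$ independent and uniform in $\{\pm n^{-1/2}\}^n$. Then $\ip u{u'}$ is a product of $k$ independent averages of $n$ random signs. Khintchine's inequality gives $\EE|\ip u{u'}|^j\le(j/n)^{kj/2}$. Since $j!\ge(j/3)^j$,
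\[
\Phi_\pi(\lambda,D)\le\sum_{j\ge1}\xi^j,\qquad\xi=3\lambda^2D^{k/2-1}n^{-k/2}.
\]
If $\xi\le1/2$ then $\Phi_\pi\le2\xi$, which gives the claim. If $\xi>1/2$, the claim is trivial.
\end{proof}

The proof of (ii) expands the objective around its maximizer. For odd $k$ it uses the Cauchy--Schwarz step of \cite{HSS}.

\begin{proof}[Proof of Theorem~\ref{thm:tensor}(ii)]
\emph{The relaxation.} Write $y=s\,x^\otimes$ with $s\ge0$ and $x\in\X$. Let $\phi(x)$ be the vector of monomials of degree at most $k$ in $x$, and let $\psi=(1,s,\sqrt s\,\phi(x))$. Let $\mathcal S$ be the set of PSD matrices in the affine hull of all the $\psi\psi^\top$. Both $y$ and $\|y-\theta\|^2$ are linear functions of $\psi\psi^\top$, so this is a relaxation of size $O(n^k)$.

Write $f\sos h$ if $h-f$ agrees on $\X$ with a sum of squares of polynomials of degree at most $k$. Let $v\in\X$ maximize $\theta(x)$. We will show that, with high probability,
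\begin{equation}\label{eq:cert}
\tfrac\mu4\,\|x^\otimes-v^\otimes\|^2\ \sos\ \mu-\theta(x).
\end{equation}
This suffices, because
\[
\|y-\theta\|^2-\val(E_\theta)=(s-\mu)^2+2s\,(\mu-\theta(x))
\]
is then a PSD quadratic form in $\psi$, which proves tightness. Moreover, the moment functional of an optimal $S$ vanishes on $(s-\mu)^2$ and on $s\|x^\otimes-v^\otimes\|^2$. By Cauchy--Schwarz, it sends $y$ to the MLE $\mu v^\otimes$.

\emph{Expansion at $v$.} Write $x^i=a_iv^i+z^i$ with $z^i\perp v^i$, and let $\zeta=\sum_i\|z^i\|^2$. On $\X$ we have $a_i^2+\|z^i\|^2=1$. The identity $1-f_1\cdots f_l=\sum_j(1-f_j)f_1\cdots f_{j-1}$ gives two facts.
\begin{enumerate}
\item[(a)] If $f$ is a product of at most $k$ factors of the forms $a_i^2$ and $\|z^i\|^2$, at least one of the second form, then $f\sos\zeta$.
\item[(b)] $\zeta/k\sos1-\prod_ia_i^2\sos2(1-\prod_ia_i)=\|x^\otimes-v^\otimes\|^2$.
\end{enumerate}
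For $I\subseteq[k]$ and a tensor $T$, let $T_I(z)$ be the value of $T$ at $z^i$ for $i\in I$ and at $v^i$ for $i\notin I$. Since $v$ is a critical point, $\theta_I=0$ when $|I|=1$. Therefore
\begin{equation}\label{eq:expand}
\theta(x)=\mu\prod_ia_i+\sum_{|I|\ge2}a^{[k]\setminus I}\bigl(\bar y_I(z)+\sigma g_I(z)\bigr).
\end{equation}
Split $I$ into two nonempty parts, and let $p,q$ be the tensor products of the $z^i$ over these parts. If $T_I(z)=p^\top Wq$ for a matrix $W$ of operator norm $\|W\|$, then by (a)
\begin{equation}\label{eq:flatten}
a^{[k]\setminus I}\,T_I(z)\ \sos\ \tfrac12\|W\|\bigl(\|a^{[k]\setminus I}p\|^2+\|q\|^2\bigr)\ \sos\ \|W\|\,\zeta .
\end{equation}

\emph{Signal terms.} Let $\eta=n^{k/4}\sqrt{\log n}$, so that $\sigma\eta\le1/C$. By $(*)$, with high probability $\delta:=\sigma\max_\X|g(x)|=O(\sigma\eta)$. From $1-\delta\le\theta(\bar x)\le\mu\le\bar y(v)+\delta$ we get $\prod_i\ip{\bar x^i}{v^i}\ge1-2\delta$. So the component of $\bar x^i$ orthogonal to $v^i$ has norm at most $2\sqrt\delta$. Hence \eqref{eq:flatten} applies to $\bar y_I$ with $\|W\|\le4\delta$.

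\emph{Noise terms.} Unless $k$ is odd and $I=[k]$, we can split $I$ into parts of size at most $k/2$. Group the modes of $g$ in each of the two parts, and apply $(*)$. This shows that \eqref{eq:flatten} applies to $g_I$ with $\|W\|=O(n^{k/4})$, simultaneously for all $v\in\X$.

Now let $k=2h+1$ and $I=[k]$. Write $g(z)=\sum_{i=1}^nz^1_i\,p^\top g_iq$. Here $p$ and $q$ are each tensor products of $h$ of the remaining $z^j$, and the $g_i$ are independent Gaussian $n^h\times n^h$ matrices. Let $\Xi=\sum_i(g_i\otimes g_i-\EE\,g_i\otimes g_i)$. By (a),
\[
\sum_i(p^\top g_iq)^2=n\|p\|^2\|q\|^2+(p\otimes p)^\top\Xi\,(q\otimes q)\ \sos\ (n+\|\Xi\|)\,\zeta .
\]
Symmetrization and the matrix Khintchine inequality \cite[Thm.~4.1.1]{Tr} give
\[
\EE\|\Xi\|=O\Bigl(\sqrt{\log n}\,\bigl(\textstyle\sum_i\EE\|g_i\|^4\bigr)^{1/2}\Bigr)=O(n^{k/2}\sqrt{\log n}).
\]
So $n+\|\Xi\|\le\eta^2$ with probability $1-o(1)$. In that event
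\[
2g(z)\ \sos\ \eta\|z^1\|^2+\eta^{-1}\sum_i(p^\top g_iq)^2\ \sos\ 2\eta\,\zeta .
\]

\emph{Conclusion.} The sum in \eqref{eq:expand} is $\sos O(\sigma\eta)\,\zeta$. For large $C$ we have $\mu\ge1/2$, and by (b) the sum is $\sos\frac\mu4\|x^\otimes-v^\otimes\|^2$. Since $\mu(1-\prod_ia_i)=\frac\mu2\|x^\otimes-v^\otimes\|^2$, this proves \eqref{eq:cert}.
\end{proof}

\subsection{Sparse PCA}

Let $\Y\subseteq\RR^{n\times n}$, $n\ge2$, consist of the matrices $xx^\top$, where $x$ is a unit vector with at most $\ell\le n$ nonzero entries.

\begin{theorem}\label{thm:sparse}
There is an absolute constant $C$ such that every SDP relaxation of size $m$ is tight with probability at most
\[
C\,(\sigma^{-2}+\ell\log n)\,\log n\,\Bigl(\frac1n+\frac{\log mn}{\ell^2}\Bigr).
\]
\end{theorem}

\begin{proof}
A union bound over supports gives $\EE\sup_\Y\ip gy=O(\sqrt{\ell\log n})$. We may assume that $\sigma^{-2}\le n$. Corollary~\ref{cor:sphere} then applies with $\lambda^2=O((\sigma^{-2}+\ell\log n)\log n)$ and $D=O(\log mn)$.

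Take $\ell$ disjoint blocks of $\lfloor n/\ell\rfloor$ coordinates. In each block, give one random coordinate the value $\pm\ell^{-1/2}$, with a random sign. Let $u=xx^\top$. The number $J$ of common nonzero coordinates of two samples is binomial, with mean $\nu\le2\ell^2/n$. Hence $\EE J^j\le(\nu+j)^j$. By Khintchine's inequality,
\[
\EE|\ip u{u'}|^j=\EE\ip x{x'}^{2j}\le\bigl(2j(\nu+j)/\ell^2\bigr)^j .
\]
Thus $\Phi_\pi(\lambda,D)\le\sum_{j\ge1}\bigl(6\lambda^2(2/n+D/\ell^2)\bigr)^j$, and we conclude as in Theorem~\ref{thm:tensor}(i).
\end{proof}

For $\ell=n^a$ with $0<a<1$, tightness at polynomial size therefore requires $1/\sigma\gtrsim\min(\ell,\sqrt n)/\log n$. Up to logarithmic factors, this is the threshold of the known polynomial-time estimators \cite{DKWB}. The MLE is already accurate for $1/\sigma\gg\sqrt{\ell\log n}$.

\section{Conclusion}

Theorem~\ref{thm:main} limits what can be gained by reformulating an estimation problem. No choice of variables or of data-independent constraints keeps a small SDP tight much beyond the low-degree threshold. For tensor PCA this limit is attained, up to logarithmic factors, by a fixed moment relaxation.

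Our bound loses a factor of order $\sqrt{\log N}$ in the noise level, which comes from the value of $\rho$ in Theorem~\ref{thm:approx}. So it cannot locate thresholds up to constants. It would be interesting to know whether that theorem holds for every fixed $\rho<1$, with a slower geometric rate. Our results concern duality gaps, and they do not exclude extracting a good estimate from a relaxation that is not tight. Finally, we leave open for which models the low-degree threshold is attained by a tight relaxation.

\appendix

\section{The two-point inequality}\label{s:appendix}

We use two facts from matrix analysis \cite[Ch.~V]{Bh}. The first is that $x\mapsto x^r$ is operator increasing for $0\le r\le1$, and operator decreasing for $-1\le r\le0$. The second is the Daleckii--Krein formula. If $X\succ0$ has eigenvalues $\nu_i$ and $\Delta$ is symmetric, then in an eigenbasis of $X$
\begin{equation}\label{eq:DK}
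\frac{d^2}{dt^2}\Big|_{t=0}\tr(X+t\Delta)^p=p\sum_{i,j}\frac{\nu_i^{p-1}-\nu_j^{p-1}}{\nu_i-\nu_j}\,\Delta_{ij}^2 ,
\end{equation}
where the quotient is read as a derivative when $\nu_i=\nu_j$. In particular, $X\mapsto\tr X^p$ is convex for $p\ge1$.

Let $\mathcal L_X$ and $\mathcal R_X$ denote left and right multiplication by $X$. For $X,X'\succ0$, the operators $\mathcal L_X$ and $\mathcal R_{X'}$ commute. They are positive definite for the Frobenius inner product, and monotone in $X$ and $X'$.

\begin{proof}[Proof of Lemma~\ref{lem:twopoint}]
Let $\bar Z=\frac12(Z_++Z_-)$ and $\Delta=\frac12(Z_+-Z_-)$. After restricting to the range of $\bar Z$, we may assume that $\bar Z\succ0$. We have $-\bar Z\preceq\Delta\preceq\bar Z$ and $\rho\le\frac12$. Hence the matrices $X_\pm=\bar Z\pm\rho\Delta$ satisfy $X_\pm\succeq\frac12\bar Z$. Define
\[
\alpha=\tfrac12\bigl(X_+^{1/2}+X_-^{1/2}\bigr),\qquad\beta=\tfrac12\bigl(X_+^{1/2}-X_-^{1/2}\bigr).
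\]
Then $(\alpha\pm\beta)^2=X_\pm$, as required, and $\alpha^2+\beta^2=\bar Z$. We compare both sides of the trace inequality with $\tr\bar Z^p$, in terms of
\[
\mathcal Q=\bigl\langle\Delta,\ (\mathcal L_{\bar Z}+\mathcal R_{\bar Z})^{p-2}\Delta\bigr\rangle .
\]

\emph{The right side.} Let $\varphi(t)=\tr X_t^p$, where $X_t=\bar Z+t\Delta$. For $|t|<1$ we have $0\prec X_t\preceq2\bar Z$. By the mean value theorem, the quotient in \eqref{eq:DK} is at least $(p-1)(\nu_i+\nu_j)^{p-2}$. Since $-1\le p-2\le0$,
\[
\varphi''(t)\ge p(p-1)\bigl\langle\Delta,(\mathcal L_{X_t}+\mathcal R_{X_t})^{p-2}\Delta\bigr\rangle\ge\tfrac12p(p-1)\,\mathcal Q .
\]
Therefore
\begin{equation}\label{eq:right}
\tfrac12(\tr Z_+^p+\tr Z_-^p)-\tr\bar Z^p\ \ge\ \tfrac14p(p-1)\,\mathcal Q .
\end{equation}

\emph{The left side.} Let $X=\alpha^2+w\beta^2=\bar Z+(w-1)\beta^2$. Then $X\preceq w\bar Z\preceq2wX_+$. By convexity and operator monotonicity,
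\[
\tr X^p-\tr\bar Z^p\le p(w-1)\tr(\beta X^{p-1}\beta)\le pw\,(2w)^{p-1}\tr(\beta X_+^{p-1}\beta).
\]
The matrix $\beta$ solves the Sylvester equation $X_+^{1/2}\beta+\beta X_-^{1/2}=\rho\Delta$. With $\mathcal L=\mathcal L_{X_+}$ and $\mathcal R=\mathcal R_{X_-}$, this reads $\beta=\rho(\mathcal L^{1/2}+\mathcal R^{1/2})^{-1}\Delta$. For positive numbers we have $l^{p-1}(\sqrt l+\sqrt r)^{-2}\le(l+r)^{p-2}$. Since $\mathcal L$ and $\mathcal R$ commute,
\[
\tr(\beta X_+^{p-1}\beta)=\rho^2\bigl\langle\Delta,\mathcal L^{p-1}(\mathcal L^{1/2}+\mathcal R^{1/2})^{-2}\Delta\bigr\rangle
\le\rho^2\bigl\langle\Delta,(\mathcal L+\mathcal R)^{p-2}\Delta\bigr\rangle\le2^{2-p}\rho^2\mathcal Q .
\]
The last step uses $\mathcal L+\mathcal R\succeq\frac12(\mathcal L_{\bar Z}+\mathcal R_{\bar Z})$. Hence
\begin{equation}\label{eq:left}
\tr(\alpha^2+w\beta^2)^p-\tr\bar Z^p\ \le\ 2pw^p\rho^2\,\mathcal Q .
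\end{equation}
The hypothesis on $\rho$ says that $2pw^p\rho^2\le\frac14p(p-1)$. So \eqref{eq:right} and \eqref{eq:left} prove the lemma.
\end{proof}

\end{document}
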